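# The finite-dimensional distributions of the Airy sheet

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give an exact formula for every finite-dimensional distribution of the Airy sheet. For thresholds satisfying the quadrangle inequality, the joint distribution function is an absolutely convergent series of explicit contour integrals. Arbitrary thresholds follow by a finite-dimensional integration. To our knowledge the result is new already for two points in non-crossing position. The proof uses a many-body kernel, analogous to the hitting kernel of Matetski, Quastel and Remenik, which we obtain by solving a priority queue with release times and deadlines.

## 1. Introduction

Given continuous functions $B_1,\dots,B_N$, put
$$G[s,t]=\max_{s=t_0\le\dots\le t_N=t}\ \sum_{l=1}^N\big(B_l(t_l)-B_l(t_{l-1})\big).$$
Let $\nu=N^{1/3}$, and let the $B_l$ be independent two-sided Brownian motions with variance $2$ and drift $-2\nu$. After Brownian rescaling, the theorem of Dauvergne, Ortmann and Virág [DOV, Theorem 1.3] says that
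$$G[x,\nu/2+y]-\nu^2\ \Longrightarrow\ \mathcal S(x,y)\tag{1}$$
in law, uniformly on compact sets. The limit $\mathcal S$ is the **Airy sheet**, predicted in [CQR]. It is the building block of the directed landscape. Each $\mathcal S(x,y)+(x-y)^2$ has the GUE Tracy–Widom law.

### Previous results

- Matetski, Quastel and Remenik [MQR] express $\mathbb P(\mathcal S(x,y)\le f(x)+g(y)\ \forall x,y)$ as a Fredholm determinant. They remark that such additive thresholds do not determine the joint law, even on a $2\times2$ grid, and they do not pursue that law.
- Borodin, Gorin and Wheeler [BGW] use shift invariance to reduce *crossing* configurations, $x_1<\dots<x_r$ and $y_1>\dots>y_r$, to the Airy$_2$ process. See also [Da, Ga].
- The multi-time formulas of [JR, Liu, LL], and of [BLL] in the periodic setting, concern a single initial condition.
- The sheet is a last passage functional of the Airy line ensemble [DOV], most recently through the isometry of Dauvergne and Syed [DS]. These descriptions characterize its law but do not evaluate its distribution functions.

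In particular, we know of no earlier formula for the joint law of $\mathcal S(0,0)$ and $\mathcal S(1,1)$.

### Results

Fix $n,m\ge1$ and points $x_0>\dots>x_n$ and $y_0<\dots<y_m$. Write
$$S_{ij}=\mathcal S(x_i,y_j),\qquad \ell_{ij}=y_j-x_i.$$
For an array $a=(a_{ij})$ let
$$\nabla a_{ij}=a_{ij}-a_{i-1,j}-a_{i,j-1}+a_{i-1,j-1},$$
where entries with a negative index are $0$. Call $(i,j)$ *interior* if $i,j\ge1$, and *boundary* if exactly one of $i,j$ is $0$. Then $\nabla\ell$ vanishes at interior sites and is positive at boundary sites. By path crossing and (1), the array $S$ lies almost surely in the cone
$$\mathcal C=\{a:\ \nabla a_{ij}\le0\text{ at all interior sites}\}.$$

For finite lists of variables, write
$$[A|B]=\prod_{\alpha\in A,\ \beta\in B}(\alpha-\beta),$$
**omitting the factors in which $\alpha$ and $\beta$ are the same variable**. For a function $f$ of one variable, $f(W)$ means $\prod_{w\in W}f(w)$. For lists of length $k$, put
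$$dW=\frac1{k!}\prod_{w\in W}\frac{dw}{2\pi\mathrm i},\qquad K_k(U,V)=\det\Big[\frac1{u_\alpha-v_\beta}\Big]_{\alpha,\beta=1}^k .$$

Take lists $U,V,X_1,\dots,X_n,Y_1,\dots,Y_m$ of $k$ variables each. We call the variables in the $X_i$ and $Y_j$ *boundary variables*. Set $W_{00}=U$, $W_{i0}=X_i$ and $W_{0j}=Y_j$. Lists with a negative index are empty. A **selection** is a choice, at each interior site, of a $k$-element subset
$$W_{ij}\subset (W_{i,j-1}\cap X_i)\cup(W_{i-1,j}\cap Y_j).$$
Define
$$\omega_{ij}=\frac{[W_{ij}|W_{ij}]\,[W_{i-1,j-1}|W_{ij}]}{[W_{i-1,j}|W_{ij}]\,[W_{i,j-1}|W_{ij}]},\qquad 
\Omega=\frac{[U|V]}{[W_{nm}|V]}\prod_{(i,j)\ne(0,0)}\omega_{ij}.$$
With $f_{ij}(w)=\exp(\nabla\ell_{ij}\,w^2+\nabla a_{ij}\,w)$, let $H_0=1$ and
$$H_k(U,V;a)=\int\prod_{i=1}^n dX_i\prod_{j=1}^m dY_j\ \sum_{\text{selections}}\Omega\prod_{(i,j)\neq(0,0)}\frac{f_{ij}(W_{ij})}{f_{ij}(V)}.\tag{2}$$

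Here $X_i$ runs over $\partial O_i$ and $Y_j$ over $\partial O_j$, positively oriented, for a **separating system** $O_1,\dots,O_{n+m}$. This means:

- each $O_l$ is a half-plane $\{\operatorname{Re}w<c_l\}$ minus finitely many disjoint closed discs contained in it;
- $\overline{O_{l+1}}\subset O_l$;
- $V$ lies in every $O_l$, and $U$ lies outside $\overline{O_1}$.

Such a system exists whenever $U$ and $V$ have no common value. If $U$ lies to the right of $V$, vertical lines suffice. We will show that the poles between boundary variables on the same contour cancel in the sum, that (2) does not depend on the system, and that $H_k$ extends to an entire function.

Let $\Gamma_+$ consist of the rays $e^{\pm\pi\mathrm i/3}[1,\infty)$ and the segment joining their endpoints. Let $\Gamma_-$ be its mirror image in the imaginary axis. Orient both upward, and put
$$\varphi(w)=\exp(-w^3/3+\ell_{00}w^2+a_{00}w).$$

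**Theorem 1.** *The series*
$$F(a)=\sum_{k\ge0}(-1)^k\int_{\Gamma_-^k}dU\int_{\Gamma_+^k}dV\ K_k(U,V)^2\,\frac{\varphi(U)}{\varphi(V)}\,H_k(U,V;a)\tag{3}$$
*converges absolutely and defines an entire function of $a$. For every $a\in\mathcal C$,*
$$\mathbb P\big(\mathcal S(x_i,y_j)\le a_{ij}\ \text{ for all } i,j\big)=F(a).$$

**Theorem 2.** *(a) Let $c$ be any real array. The polyhedron $D_c=\{s: s\le a\le c\text{ for some }a\in\mathcal C\}$ has a bounded set of maximal elements in the entrywise order. If $\chi$ is smooth, compactly supported and equal to $1$ near that set, then*
$$\mathbb P\big(\mathcal S(x_i,y_j)\le c_{ij}\ \text{ for all } i,j\big)=\int_{D_c}\Big(\prod_{i,j}\frac{\partial}{\partial a_{ij}}\Big)(\chi F)(a)\,da .$$

*(b) Let $x<x'$ and $y<y'$. Take $n=m=1$ and $(x_0,x_1,y_0,y_1)=(x',x,y,y')$, and write $F=F(a_{00},a_{10},a_{01},a_{11})$. Then*
$$\mathbb P\big(\mathcal S(x,y)\le \alpha,\ \mathcal S(x',y')\le \beta\big)=\int_{\mathbb R}\frac{\partial F}{\partial a_{00}}(t,\alpha,\beta,\alpha+\beta-t)\,dt .$$

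Every finite set of points lies in a grid, so these theorems give all finite-dimensional distributions. When $n=m=1$, a selection is a splitting $X_1\cup Y_1=W\sqcup W^c$ into two $k$-sets, with $W=W_{11}$, and
$$\Omega=\frac{[U|V]\,[X_1|X_1]\,[Y_1|Y_1]}{[U|W^c]\,[W^c|W]\,[W|V]} .$$
We also obtain an exact formula for Brownian last passage percolation with any number of lines and arbitrary drifts; see (12).

### Method

The key idea of [MQR] is to treat the initial data as a barrier, on the same footing as the final thresholds, and to encode it in a hitting kernel that does not depend on the elapsed time. Time then enters through an explicit multiplier.

The function $H_k$ resembles a $k$-body version of that kernel. For additive thresholds, $K_k^2H_k$ factors into two determinants. The entries of the first are
$$\int\frac{\prod_i f_{i0}(w_i)/f_{i0}(v)}{(u-w_1)(w_1-w_2)\cdots(w_n-v)}\prod_i\frac{dw_i}{2\pi\mathrm i},$$
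and the second has $f_{0j}$ in place of $f_{i0}$. Up to normalization, these are double Laplace transforms of the kernel of Brownian motion killed at a barrier. This factorization is not used in the proofs. For general thresholds, the sum over selections couples the two barriers. The same $H_k$ appears for every $N$, so in the limit (1) only the multiplier changes.

We borrow several other ideas. The eigenfunctions in Section 3 are a degenerate form of the multi-species Bethe ansatz [Ta, BW], and projecting priority queues onto their top classes is standard [FM]. Chains of Cauchy determinants appear in [Liu, LL]. The residue expansion in Section 7 is in the spirit of [BO]. We prove what we need. The substantial external input is (1).

Throughout, $p(W)=\sum_{w\in W}w$.

## 2. Selections as residues

Given weights $g_{ij}$ at the interior sites, put
$$I=\sum_{\text{selections}}\frac1{[W_{nm}|V]}\prod_{\text{interior}}\omega_{ij}\,g_{ij}(W_{ij}).$$

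**Lemma 3.** *Suppose the boundary variables have distinct values. Then*
$$I=\oint\frac1{[W_{nm}|V]}\prod_{\text{interior}}\omega_{ij}\,g_{ij}(W_{ij})\,dW_{ij},$$
*where each interior $W_{ij}$ is now a list of $k$ integration variables, in either of the following situations.*

*(a) The $W_{ij}$ run clockwise over small circles with a common set of centres and radii increasing in $i+j$. The smallest circles enclose all boundary variables. The largest closed discs are disjoint and avoid $V$, and the weights are holomorphic on them.*

*(b) The weights are $g_{ij}(w)=w^{-\kappa_{ij}}$ with integers $\kappa_{ij}\ge0$. Every $W_{ij}$ with $(i,j)\ne(0,0)$ lies on $\partial O_{i+j}$, where the $O_l$ are bounded open sets with smooth boundary, containing $V$ and $0$, with $\overline{O_{l+1}}\subset O_l$.*

*Proof.* Integrate the interior lists in lexicographic order, taking residues on the right-hand side of each oriented contour. Suppose the earlier lists have been replaced by a partial selection, and let $w$ be a variable of $W_{ij}$.

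In case (b) the integrand is $O(w^{-2})$, by counting degrees, so infinity does not contribute. In both cases, the only poles on the relevant side come from
$$\frac{[W_{i-1,j-1}|w]}{[W_{i-1,j}|w]\,[W_{i,j-1}|w]}.$$
Elements of $W_{i-1,j}$ outside $Y_j$ lie in $W_{i-1,j-1}\cap X_{i-1}$. Elements of $W_{i,j-1}$ outside $X_i$ lie in $W_{i-1,j-1}\cap Y_{j-1}$. The numerator cancels both groups. This leaves simple poles at $(W_{i,j-1}\cap X_i)\cup(W_{i-1,j}\cap Y_j)$.

The factor $[W_{ij}|W_{ij}]$ forces different variables to take different poles, and the $k!$ orderings cancel the $1/k!$ in $dW_{ij}$. With our orientation, taking the pole at $\alpha$ deletes the factor $1/(\alpha-w)$ and sets $w=\alpha$. This is the omission convention for brackets. ∎

Put $J=[X_n|V]\,[Y_m|V]\,I$. Since $W_{nm}\subset X_n\cup Y_m$, the terms of $J$ have poles only where two boundary variables coincide. By (a), the sum is holomorphic at generic points of these hyperplanes. Hence **$J$ is holomorphic wherever the weights are**.

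With $X_0=Y_0=U$ and $X_{n+1}=Y_{m+1}=V$, we have
$$\sum_{\text{selections}}\Omega\prod_{\text{interior}}g_{ij}(W_{ij})
=[U|V]\;J\;\frac{\prod_{i=1}^n[X_i|X_i]}{\prod_{i=0}^n[X_i|X_{i+1}]}\;\frac{\prod_{j=1}^m[Y_j|Y_j]}{\prod_{j=0}^m[Y_j|Y_{j+1}]}.\tag{4}$$
So the integrand of (2) has no singularity on its contours.

The boundary weights $f_{ij}$ have Gaussian decay in vertical strips. With interior weights $f_{ij}$, the function $J$ grows at most exponentially, being an entire quotient of an exponential polynomial by a polynomial. Thus (2) converges absolutely.

## 3. A priority queue with deadlines

Let $\Pi_1,\dots,\Pi_N$ be independent two-sided Poisson counting processes with rates $V=(v_1,\dots,v_N)$. Put
$$Q[s,t]=\inf_{s=t_0\le\dots\le t_N=t}\sum_{l=1}^N\big(\Pi_l(t_l)-\Pi_l(t_{l-1})\big).$$
Fix $T$ with $L:=T+\ell_{00}>0$. Fix integers $\kappa_{ij}\ge0$ at all sites, and let $b_{ij}=\sum_{i'\le i,\,j'\le j}\kappa_{i'j'}$. We compute the probability of
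$$\mathcal E=\{Q[x_i,T+y_j]\ge b_{ij}\text{ for all }i,j\}.$$

Consider $N$ stations in series. At time $x_i$, release $\kappa_{ij}$ customers of class $j$ into station 1, with deadline $T+y_j$. Fix a total priority order in which lower classes have higher priority. At each jump of $\Pi_l$, the customer of highest priority at station $l$, if there is one, moves on.

*Almost surely, $\mathcal E$ is the event that every customer leaves station $N$ by its deadline.* To see this, note that the customers of classes at most $j$ form an ordinary tandem queue. Their cumulative arrivals $d_0$ and departures $d_l$ from station $l$ satisfy the usual reflection identity
$$d_l(t)=\inf_{s\le t}\{d_{l-1}(s)+\Pi_l(t)-\Pi_l(s)\}.$$
Hence $d_N(t)=\inf_{s\le t}\{d_0(s)+Q[s,t]\}$. The function $Q[s,t]$ is nonincreasing in $s$, and $d_0=b_{nj}-b_{ij}$ just before $x_i$. So $d_N(T+y_j)=b_{nj}$ exactly when $Q[x_i,T+y_j]\ge b_{ij}$ for all $i$.

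### A pairing

For a list $W$ of nonzero numbers, let $\Lambda_W(z)=\prod_{w\in W}(1-z/w)$. For an entire function $f$ of $z=(z_1,\dots,z_r)$, define
$$\langle f\rangle=\oint f(z)\prod_{c<d}\Big(1-\frac{z_c}{z_d}\Big)\prod_{c=1}^r\frac{dz_c}{2\pi\mathrm i\,z_c\Lambda_V(z_c)},$$
with all variables on one large circle. This definition and its algebraic properties below make sense for any nonzero complex $v_l$.

Let $s_c$ exchange $z_c$ and $z_{c+1}$. The Demazure operators
$$\pi_cf=\frac{z_cf-z_{c+1}\,s_cf}{z_c-z_{c+1}}$$
satisfy the braid relations, so $\pi_\sigma$ is defined for each permutation $\sigma$ by any reduced word. The function $\pi_cf$ is $s_c$-invariant, $\pi_c1=1$, and $\pi_c$ commutes with multiplication by $s_c$-invariant functions.

The weight in $\langle\cdot\rangle$ is $1-z_c/z_{c+1}$ times an $s_c$-invariant factor, and
$$(1-z_c/z_{c+1})\,\pi_cf=s_cf-(z_c/z_{c+1})f.$$
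Therefore $\langle\pi_cf\rangle=\langle f\rangle$, and
$$\langle g\,\pi_cf\rangle=\langle\pi_cg\;\pi_cf\rangle=\langle f\,\pi_cg\rangle.\tag{5}$$

Write $f\equiv f'$ if $\langle(f-f')g\rangle=0$ for every entire $g$. This relation is preserved by multiplication by entire functions and, by (5), by each $\pi_c$. It is also preserved by adjoining an unused last variable, as one sees by integrating that variable first.

For a function $f$ of $r-1$ variables and $1\le c\le r$, put $R_cf=\pi_c\cdots\pi_{r-1}f$, a function of $r$ variables. For a polynomial $g$ of degree at most $N$ in each of $r$ variables, put
$$D_cg=\lim_{z_c\to\infty}g/\Lambda_V(z_c),$$
renumbering the remaining variables in order. The $\pi_c$ preserve this degree bound, and their definition gives $D_{c+1}\pi_c=D_c$. Using (5) and then sending the $z_r$ contour to infinity, we get
$$\langle g\,R_cf\rangle=\langle (D_cg)\,f\rangle,\tag{6}$$
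where the right side is the pairing in $r-1$ variables.

### Eigenfunctions

Number the $r$ customers released so far in order of increasing priority. The state is $h\in\{0,\dots,N\}^r$, where $h_c$ is the number of stations that customer $c$ has passed. Let $\mathcal L$ be the generator between releases.

Put $q_e(z)=\prod_{l\le e}(1-z/v_l)$. Let $h^+$ be the decreasing rearrangement of $h$, choose $\sigma$ with $h_{\sigma(c)}=h^+_c$, and define
$$E_{h^+}=\prod_c q_{h^+_c}(z_c),\qquad E_h=\pi_\sigma E_{h^+}.$$
The choice of $\sigma$ is irrelevant, since $\pi_c$ fixes $E_{h^+}$ when $h_c^+=h^+_{c+1}$.

**Lemma 4.**

*(a) Inserting a $0$ at position $c$ of $h$ replaces $E_h$ by $R_cE_h$.*

*(b) $D_rE_h=\mathbf 1_{h_r=N}\,E_{(h_1,\dots,h_{r-1})}$.*

*(c) $\mathcal LE_h\equiv-p(z)E_h$, where $\mathcal L$ acts on $h$.*

*Proof.* (a) If $h$ has length $r-1$, the new state is obtained from $(h^+,0)$ by the permutation $s_c\cdots s_{r-1}\sigma$. Lengths add in this product.

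(b) Write $\sigma=\sigma's_{r-1}\cdots s_c$, where $c=\sigma^{-1}(r)$ and $\sigma'$ fixes $r$. Lengths add, so $D_rE_h=\pi_{\sigma'}D_cE_{h^+}$. Now use $q_e/\Lambda_V\to\mathbf 1_{e=N}$ at infinity.

(c) Take $\sigma$ of minimal length, so that it is increasing on each block of equal entries of $h^+$. Let $c,\dots,d$ be such a block, with value $e<N$. At rate $v=v_{e+1}$, customer $\sigma(d)$ advances.

The new state $h'$ is obtained by raising the $c$th entry of $h^+$ and applying $\sigma s_{d-1}\cdots s_c$. Lengths add. Since $\pi_{d-1}\cdots\pi_cz_c=z_c+\dots+z_d$,
$$E_{h'}=\pi_\sigma\pi_{d-1}\cdots\pi_c\big[(1-z_c/v)E_{h^+}\big]=E_h-v^{-1}\pi_\sigma\big[(z_c+\dots+z_d)E_{h^+}\big].$$
Sum over blocks. If $l$ customers have left the system, then
$$\mathcal LE_h=-p(z)E_h+\pi_\sigma\big[(z_1+\dots+z_l)E_{h^+}\big].$$

Pair the last term with an entire function and move $\pi_\sigma$ across by (5). The factor $E_{h^+}$ cancels $\Lambda_V(z_1)\cdots\Lambda_V(z_l)$. Integrating $z_1,\dots,z_l$ in this order, each has only a simple pole at $0$. All are set to $0$, so the pairing vanishes. ∎

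By (c), the function $\langle g\,e^{-tp(z)}E_h\rangle$ solves the backward equation of a finite Markov chain. Thus, in the absence of releases,
$$\mathbb E_h\big[E_{h(t)}\big]\equiv e^{-tp(z)}E_h.\tag{7}$$
Let $\mathcal R_i$ be the product of the operators $R_c$ that insert the customers released at $x_i$. By (a) and (7), the expectation of $E_h$ just after time $x_0$ is equivalent to
$$\Psi=\mathcal R_0\,e^{-(x_0-x_1)p(z)}\,\mathcal R_1\cdots e^{-(x_{n-1}-x_n)p(z)}\,\mathcal R_n1 .$$

Next, start from a state $h$ at time $s$, with deadlines $\tau_1\ge\dots\ge\tau_r\ge s$ and no further releases. The probability of meeting all deadlines is
$$\big\langle e^{-\sum_c(\tau_c-s)z_c}E_h\big\rangle .$$
Indeed, for $s=\tau_r$ this follows by induction on $r$, using (6) with $c=r$ and part (b). Then (7) extends it to $s<\tau_r$.

Writing $j(c)$ for the class of customer $c$, we conclude that
$$\mathbb P(\mathcal E)=\big\langle e^{-Lp(z)}\Phi\big\rangle,\qquad \Phi=e^{-\sum_c(y_{j(c)}-y_0)z_c}\,\Psi.\tag{8}$$
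**The entire function $\Phi$ depends on neither $N$ nor $V$**, and $\Phi(0)=1$.

## 4. From customers to stations

Formula (8) has one variable per customer. We now exchange these for lists with one variable per station. For a list $W$ of $N$ variables, put
$$\mathsf B(dW\mid P,P')=\frac{[W|W]\,[P|P']}{[P|W]\,[W|P']}\,dW .$$

**Lemma 5.** *Let $Z_q,Z_{q-1},\dots,Z_0$ be consecutive, possibly empty, blocks of the $z$-variables, starting from $z_1$. Put $Z_{\ge j}=Z_j\cup\dots\cup Z_q$. Let $O'_0,\dots,O'_q$ be bounded open sets with smooth boundary, containing $V$ and $0$, with $\overline{O'_{j+1}}\subset O'_j$. Let $P_j$ be a finite, possibly empty, list outside $\overline{O'_j}$, and let $t_j\in\mathbb R$. Then, with $W_j$ on $\partial O'_j$ and $W_{q+1}=V$,*
$$\prod_{j=0}^q e^{-t_jp(Z_{\ge j})}\Lambda_{P_j}(Z_j)\ \equiv\ \oint\prod_{j=0}^q\mathsf B(dW_j\mid P_j,W_{j+1})\,e^{t_j(p(W_j)-p(V))}\Lambda_{W_j}(Z_j).$$

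*Proof.* By continuity, assume the $v_l$ are distinct. Take small distinct numbers $\eta_1,\dots,\eta_r$, and deform the weight of the pairing to
$$\frac{\prod_{c<d}(z_d-z_c)}{\prod_d\big(\Lambda_V(z_d)\prod_{c\le d}(z_d-\eta_c)\big)}.$$
At $\eta=0$ this is the original weight. The deformed pairing is a linear combination of evaluations at points with distinct coordinates $z_d\in V\cup\{\eta_1,\dots,\eta_d\}$.

Let $\eta^j$ list those $\eta_c$ for which $z_c\in Z_j$. On both sides of the claim, replace each factor $\Lambda_P(Z_j)$ by $[P|Z_j]/[P|\eta^j]$. Fix one of the evaluation points and define the $N$-element sets
$$M_j=(V\cup\eta^j\cup\dots\cup\eta^q)\setminus Z_{\ge j},\qquad M_{q+1}=V.$$
Since $M_j\sqcup Z_j=M_{j+1}\sqcup\eta^j$,
$$\frac{[W|Z_j]}{[W|\eta^j]\,[W|M_{j+1}]}=\frac1{[W|M_j]},\qquad 
\frac{[P_j|M_{j+1}]}{[P_j|M_j]}=\frac{[P_j|Z_j]}{[P_j|\eta^j]}.$$

Integration against $[W|W]\,dW/[W|M_j]$ evaluates a symmetric holomorphic function at $M_j$. So integrating $W_q,\dots,W_0$ in turn sets $W_j=M_j$. The result is the deformed left side multiplied by
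$$\exp\sum_jt_j\,p(\eta^j\cup\dots\cup\eta^q).$$
This factor does not depend on the evaluation point. Pair with any entire function and let $\eta\to0$. ∎

For $U,V\in(\mathbb C\setminus\{0\})^N$, define
$$H^{\rm P}_N(U,V)=\Big\langle\Phi\prod_c\Lambda_U(z_c)\Big\rangle .$$
This function is holomorphic, and it depends on $U,V$ only through $\Lambda_U/\Lambda_V$. Hence the family has the **cancellation property**: it is symmetric in $U$ and in $V$, it equals $1$ for $N=0$, and setting $u_N=v_N$ gives the function with $N-1$ variables in each list.

**Proposition 6.** *With $U$ on a circle around $V$ and $0$,*
$$\mathbb P(\mathcal E)=\oint dU\,\frac{[U|U]}{[U|V]}\,e^{L(p(U)-p(V))}\,H^{\rm P}_N(U,V).\tag{9}$$
*Put $g_{00}(w)=w^{-\kappa_{00}}$, and $g_{ij}(w)=e^{\nabla\ell_{ij}w}w^{-\kappa_{ij}}$ at the other sites. For sets $O_l$ as in Lemma 3(b), with $U$ outside $\overline{O_1}$,*
$$H^{\rm P}_N(U,V)=\oint\prod_i dX_i\prod_j dY_j\sum_{\text{selections}}\Omega\,\prod_{i,j}\frac{g_{ij}(W_{ij})}{g_{ij}(V)}.\tag{10}$$

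*Proof.* For (9), apply Lemma 5 to (8) with a single block containing all variables, $P_0$ empty and $t_0=L$.

For (10), let $Z_j$ be the block of variables of class $j$. The blocks occur in the order $Z_m,\dots,Z_0$. We place $W_{ij}$ on $\partial O_{i+j}$, and set $W_{i,m+1}=V$.

First apply Lemma 5 to the blocks $Z_m,\dots,Z_1$, with $P_j=U$ and $t_j=y_j-y_{j-1}$. This writes $H^{\rm P}_N$ as the integral of
$$\Big\langle\Psi\prod_{j=0}^m\Lambda_{W_{0j}}(Z_j)\Big\rangle
\quad\text{against}\quad
\prod_{j=1}^m\mathsf B(dW_{0j}\mid U,W_{0,j+1})\,e^{\nabla\ell_{0j}(p(W_{0j})-p(V))}.$$

Remove $\mathcal R_0$ from $\Psi$ using (6). Each removed customer of class $j$ contributes
$$\lim_{z\to\infty}\frac{\Lambda_{W_{0j}}(z)}{\Lambda_V(z)}=\frac{\prod_{v\in V}v}{\prod_{w\in W_{0j}}w}.$$
The factor $e^{-(x_0-x_1)p(z)}$ is now exposed. Absorb it by Lemma 5, applied to the remaining variables with $P_j=W_{0j}$, $t_0=x_0-x_1$ and all other $t_j=0$. This introduces the lists $W_{1j}$.

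Continue until no customer remains. The weights collected are exactly those in (10). The kernels collected are
$$\prod_{j=1}^m\mathsf B(dW_{0j}\mid U,W_{0,j+1})=\frac{[U|V]}{[W_{0m}|V]}\prod_{j=1}^m\omega_{0j}\,dW_{0j}$$
and, for $i=1,\dots,n$,
$$\prod_{j=0}^m\mathsf B(dW_{ij}\mid W_{i-1,j},W_{i,j+1})=\frac{[W_{i-1,m}|V]}{[W_{im}|V]}\prod_{j=0}^m\omega_{ij}\,dW_{ij}.$$
Their product is $\Omega\prod dW_{ij}$. Lemma 3(b) evaluates the interior integrals. ∎

## 5. Brownian last passage percolation

**Proposition 7.** *The integral (2) does not depend on the separating system. It extends to an entire function of $(U,V,a)$, and the family $(H_k)$ has the cancellation property.*

*Moreover, let $B_1,\dots,B_N$ be independent Brownian motions with variance $2$ and drifts $-2v_1,\dots,-2v_N$. Let $a\in\mathcal C$, $A\in\mathbb R$, $L=T+\ell_{00}>0$, and*
$$\psi(w)=e^{Lw^2+Aw}.\tag{11}$$
*Then, with $U$ on a vertical line to the right of $V$,*
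$$\mathbb P\big(G[x_i,T+y_j]\le A+a_{ij}-a_{00}\ \ \forall i,j\big)=\int dU\,\frac{[U|U]}{[U|V]}\,\frac{\psi(U)}{\psi(V)}\,H_N(U,V;a).\tag{12}$$

*Proof.* First let $a\in\mathcal C$. For small $\varepsilon>0$, put $\lambda=2\varepsilon^{-2}$ and $\hat w=\lambda(1+\varepsilon w)$. Set
$$\kappa_{00}=\lceil\lambda L-A/\varepsilon\rceil,\qquad \kappa_{ij}=\lceil\lambda\nabla\ell_{ij}-\nabla a_{ij}/\varepsilon\rceil\ \text{ at the other sites}.$$
These integers are nonnegative. At interior sites this is where we use $a\in\mathcal C$. The functions
$$H_k^\varepsilon(U,V)=H_k^{\rm P}(\hat U,\hat V)\,g_{00}(\hat V)/g_{00}(\hat U)$$
are holomorphic in the polydisc of radius $1/\varepsilon$ and have the cancellation property.

*Convergence of the kernels.* The form $\Omega\prod dX_i\prod dY_j$ is invariant under a common affine change of all variables. For $(i,j)\neq(0,0)$, Taylor expansion gives $g_{ij}(\hat w)/g_{ij}(\lambda)\to f_{ij}(w)$ locally uniformly.

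Given a separating system, replace each half-plane by the disc $|1+\varepsilon w|<1+\varepsilon c_l$, keeping the holes. The images under $w\mapsto\hat w$ are admissible in (10). On the large circle,
$$c_l-\operatorname{Re}w=\frac{\varepsilon|w-c_l|^2}{2(1+\varepsilon c_l)}.$$
So the normalized boundary weights are at most $Ce^{-c|w|^2}$, and the normalized interior weights are bounded, uniformly in $\varepsilon$.

By (4) and the holomorphy of $J$, we may give each boundary variable its own slightly displaced contour. All denominators in $\Omega$ are then bounded away from zero, and each $\Omega$ grows at most polynomially. Dominated convergence shows that $H^\varepsilon_k$ converges to (2), locally uniformly where $U$ and $V$ have no common value. In particular, (2) does not depend on the system.

*Entire extension.* The convergence is uniform on each torus $\{|u_\alpha|=M,\ |v_\beta|=2M\text{ for all }\alpha,\beta\}$. By the maximum principle it is locally uniform on $\mathbb C^{2k}$. The limit is entire and has the cancellation property.

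For fixed contours, (2) is entire in $a$, and $\mathcal C$ has nonempty interior among real arrays. By the identity theorem, three statements therefore extend to all complex $a$: independence of the contours, agreement with the Cauchy integral over these tori, and cancellation. That Cauchy integral is jointly holomorphic in $(U,V,a)$.

*The probability.* Give $\Pi_l$ the rate $\hat v_l$. By Donsker's theorem, $\varepsilon(\lambda t-\Pi_l(t))$ converges to $B_l$. Hence $\varepsilon(\lambda(t-s)-Q[s,t])$ converges jointly in law to $G[s,t]$. Also
$$b_{ij}=\lambda(T+\ell_{ij})-(A+a_{ij}-a_{00})/\varepsilon+O(1).$$
Thus $\mathbb P(\mathcal E)$ converges to the left side of (12) for all but countably many $A$.

Insert (10) into (9), with $U$ on an outermost circle. The dominated convergence argument above, now including $U$, gives the right side of (12). The right side is continuous in $A$ and the left side is right-continuous, so (12) holds for every $A$. ∎

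## 6. A bound uniform in $k$

Let $\|\cdot\|$ be the Euclidean norm. In this section $a$ ranges over a compact set of complex arrays. Constants may depend on this set and on the grid, but not on $k$.

**Proposition 8.** *For all $k\ge1$ and all $U,V$,*
$$|H_k(U,V)|\le e^{C(k^2+\|U\|^2+\|V\|^2)}.\tag{13}$$
*If $|u_\alpha-v_\beta|\ge1$ for all $\alpha,\beta$, then*
$$|K_k(U,V)H_k(U,V)|\le C^kk^{k/2}e^{C(\|U\|^2+\|V\|^2)}.\tag{14}$$

The factor $e^{Ck^2}$ in (13) is too large for summing (3). Cancellation and antisymmetry will remove it. We first record a way to discard apparent singularities. Put $\rho=\sqrt k$ and
$$\delta(w)=\sum_{\alpha<\beta}\Big|\log\frac{|w_\alpha-w_\beta|}{\rho}\Big|.$$

**Lemma 9.** *Let $f$ be entire in $d\le C_0k$ variables, and let $\theta>0$. Suppose that $\log|f(w)|\le M+C_0\delta(w)+\theta\|w\|^2$ whenever the variables are distinct. Then everywhere*
$$\log|f(w)|\le M+C(C_0,\theta)\,k^2+2\theta\|w\|^2 .$$

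*Proof.* By subharmonicity, $\log|f(w)|$ is at most its mean over the torus with centre $w$ and all radii $\rho$. The mean of $\|\cdot\|^2$ there is $\|w\|^2+dk$.

For a point $w'$ of the torus, let $t=|w'_\alpha-w'_\beta|/\rho$. Jensen's formula shows that $\log t$ has nonnegative mean. Also $t\le2+(|w_\alpha|+|w_\beta|)/\rho$. Since $|\log t|=2\log^+t-\log t$, the mean of $\delta$ is at most
$$d^2+\frac{2d}{\rho}\sum_\alpha|w_\alpha|\le C(k^2+k\|w\|).$$
Young's inequality finishes the proof. ∎

*Proof of Proposition 8.*

**Step 1: the function $J$.** Take the interior weights to be $f_{ij}$, and let $w$ list all the variables $U,V,X_i,Y_j$. There are at most $4^{knm}$ selections.

Each interior $\omega_{ij}$ has degree $(k^2-k)+k^2-(2k^2-k)=0$. So each term of $J$ is, up to sign, a product of powers of differences of variables, with bounded exponents and total degree $k^2$, times a factor of modulus at most $e^{C\sum|w_\alpha|}$. Lemma 9 gives, for every $\theta>0$,
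$$|J|\le\rho^{k^2}e^{C_\theta k^2+\theta\|w\|^2}.\tag{15}$$
Fix $\theta$ smaller than half of every boundary value of $\nabla\ell$.

**Step 2: proof of (13).** Suppose all entries of $U$ and $V$ are distinct. By Cauchy's determinant formula, the right side of (4) equals
$$\pm\frac{[U|V]}{[U|U]\,[V|V]}\;J\;\prod_{i=0}^nK_k(X_i,X_{i+1})\prod_{j=0}^mK_k(Y_j,Y_{j+1}).$$
Expand the determinants into $k!^{\,n+m+2}\le e^{Ck^2}$ terms. In each term, the integration variables are partitioned into $2k$ strings
$$\frac1{(u-w_1)(w_1-w_2)\cdots(w_q-v)},\qquad q\in\{n,m\}.$$
Each $u\in U$ and each $v\in V$ is an endpoint of exactly two strings. All other factors are entire in the integration variables. By (15), their product has Gaussian decay in vertical strips.

We may therefore use, for each string, any separating system for its own pair $(u,v)$. Indeed, given two such systems, choose a third whose smallest set contains the closures of all their sets. Moving $w_1,w_2,\dots$ in this order from either system to the third crosses no pole.

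Put $r_0=\min(1,|u-v|)$. Integrate $w_l$ over the line $\operatorname{Re}w=|u|+|v|+q+2-l$ together with the clockwise circle of radius $lr_0/(q+1)$ about $u$. Every denominator in the string is then at least $r_0/(q+1)$ in modulus. Including the boundary weights and the factors $e^{\theta|w_l|^2}$, the absolute integral of the string is at most
$$Cr_0^{-C}e^{C(|u|^2+|v|^2)}.$$

The factors $1/f_{ij}(V)$ contribute at most $e^{C(k+\|V\|^2)}$. Altogether,
$$|H_k|\le\frac{\rho^{k^2}\,|[U|V]|}{|[U|U]\,[V|V]|}\ e^{C(k^2+\|U\|^2+\|V\|^2)}\prod_{\alpha,\beta}\Big(1+\frac1{|u_\alpha-v_\beta|}\Big)^C.$$
The first fraction is at most $\rho^{2k}e^{2\delta(U,V)}$. Since $\rho\ge1$, the last product is at most $e^{Ck^2+C\delta(U,V)}$. As $H_k$ is entire, Lemma 9 gives (13).

**Step 3: proof of (14).** Consider families $P=(P_k(U,V))_{k\ge0}$ that are antisymmetric in $U$ and in $V$. Define
$$(P\wedge P')_k=\sum_{\substack{\mathcal I,\mathcal J\subset\{1,\dots,k\}\\|\mathcal I|=|\mathcal J|}}(-1)^{\sum\mathcal I+\sum\mathcal J}\,P_{|\mathcal I|}(U_{\mathcal I},V_{\mathcal J})\,P'_{k-|\mathcal I|}(U_{\mathcal I^c},V_{\mathcal J^c}).$$
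This is the exterior product in each of the two lists, so it is associative. Let $K_k^-=(-1)^kK_k$. Expanding the determinant of a sum of two opposite matrices shows that $K^-\wedge K$ is the unit $(1,0,0,\dots)$. Put
$$\Theta=(KH)\wedge K^-,\qquad\text{so that}\qquad KH=\Theta\wedge K.$$

By cancellation, the residue of $K_kH_k$ at $u_k=v_k$ is $K_{k-1}H_{k-1}$. The residue of $K^-_k$ there is $-K^-_{k-1}$. So in $\Theta_k$:

- the terms with $k\in\mathcal I\cap\mathcal J$ have total residue $\Theta_{k-1}$;
- the terms with $k\notin\mathcal I\cup\mathcal J$ have total residue $-\Theta_{k-1}$;
- the other terms have no pole at $u_k=v_k$.

All possible poles are simple. By antisymmetry, $\Theta_k$ is entire.

Use (13), the bound $|K_k|\le k!\prod_{\alpha,\beta}(1+|u_\alpha-v_\beta|^{-1})$, and Lemma 9. They give, for some $C_1>0$,
$$|\Theta_k(U,V)|\le e^{C_1(k^2+\|U\|^2+\|V\|^2)}.$$
By antisymmetry, $t\mapsto\Theta_k(tU,tV)$ vanishes at $0$ to order at least $k(k-1)$, which is at least $k^2/2$ for $k\ge2$. The Schwarz lemma on the disc $|t|\le e^{2C_1}$ gives
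$$|\Theta_k(U,V)|\le \exp\big(C_1e^{4C_1}(\|U\|^2+\|V\|^2)\big).$$
For $k\le1$ the same bound holds with an extra constant factor.

Finally, $(\Theta\wedge K)_k$ has at most $4^k$ terms. When all $|u_\alpha-v_\beta|\ge1$, Hadamard's inequality bounds each Cauchy determinant in it by $k^{k/2}$. This proves (14). ∎

## 7. Proof of Theorem 1

The contours $\Gamma_-$ and $\Gamma_+$ are at distance $1$. The functions $\varphi$ on $\Gamma_-$ and $1/\varphi$ on $\Gamma_+$ are bounded by $Ce^{-c|w|^3}$. By (14) and Hadamard's inequality, the $k$th term of (3) is at most
$$C^kk^k/k!^2,\tag{16}$$
locally uniformly in $a$. So $F$ is entire.

Now fix $a\in\mathcal C$. In (12) take
$$\nu=N^{1/3},\qquad T=\nu/2,\qquad A=\nu^2+a_{00},$$
and take distinct real $v_l$ close to $\nu$. Let $N$ be so large that $L$ exceeds the constant in (13). We may then move all the $U$ contours to $\operatorname{Re}u=-1$, collecting residues at $V$.

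Because of the factor $[U|U]$, different variables take different poles. Suppose the poles taken form $V^\circ\subset V$. Let $V'=V\setminus V^\circ$ have size $k$, and let $U'$ list the $k$ remaining integration variables. By cancellation, $H_N$ becomes $H_k(U',V')$. The rational factor becomes
$$\frac{[U'|U']\,[U'|V^\circ]}{[U'|V']\,[V'|V^\circ]}=\frac{[U'|U']\,[U'|V]}{[U'|V']^2\,[V'|V^\circ]},$$
and the factor $1/N!$ becomes $1/k!$.

Summing over subsets $V'$ with weight $1/[V'|V^\circ]$ is the same as integrating $k$ new variables $V'$ around $V$ against $[V'|V']\,dV'/[V'|V]$. Also
$$\frac{[U'|U']\,[V'|V']}{[U'|V']^2}=K_k(U',V')^2.$$
Let all $v_l\to\nu$ and drop the primes. We obtain
$$\mathbb P\big(G[x_i,\nu/2+y_j]-\nu^2\le a_{ij}\ \forall i,j\big)=\sum_{k=0}^N\int dU\oint dV\,K_k(U,V)^2\,\frac{\varphi_N(U)}{\varphi_N(V)}\,H_k(U,V),\tag{17}$$
where $V$ runs counterclockwise around $\nu$ and
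$$\varphi_N(w)=\psi(w)(1-w/\nu)^N=e^{\nu^3\gamma(w/\nu)+\ell_{00}w^2+a_{00}w},\qquad\gamma(\zeta)=\zeta+\frac{\zeta^2}2+\log(1-\zeta).$$
Since $\gamma(\zeta)=-\zeta^3/3+O(\zeta^4)$, we have $\varphi_N\to\varphi$ locally uniformly.

For large $N$, (13) allows us to deform the $U$ contours to $\Gamma_-$, because $\operatorname{Re}u^2\le-|u|^2/2$ far out in the sectors swept. For the $V$ contours take $\Gamma_+\cap\{|v|\le2\nu\}$, closed by the right half of the circle $|v-\nu|=\sqrt3\,\nu$. This loop runs down $\Gamma_+$, which produces the sign $(-1)^k$ in (3).

From $\gamma'(\zeta)=-\zeta^2/(1-\zeta)$ we get
$$\operatorname{Re}\gamma(re^{\pm2\pi\mathrm i/3})=-\int_0^r\frac{s^2(1+s/2)}{1+s+s^2}\,ds\le-c\min(r^2,r^3)\qquad(r\ge0),$$
$$\operatorname{Re}\gamma(re^{\pm\pi\mathrm i/3})=\int_0^r\frac{s^2(1-s/2)}{1-s+s^2}\,ds\ge cr^3\qquad(0\le r\le2).$$
On the closing arc, where $|\vartheta|\le\pi/2$,
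$$\operatorname{Re}\gamma(1+\sqrt3e^{\mathrm i\vartheta})=2\sqrt3\cos\vartheta+3\cos^2\vartheta+\log\sqrt3\ \ge\ \log\sqrt3 .$$

So for every $M$ and all sufficiently large $N$, on the respective contours,
$$|\varphi_N(u)|\le C_Me^{-M|u|^2},\qquad|\varphi_N(v)|^{-1}\le C_Me^{-M|v|^2}.$$
Take $M$ larger than the constant in (14). Each term of (17) then converges to the corresponding term of (3), and it obeys (16) uniformly in $N$. Hence the right side of (17) tends to $F(a)$.

By (1) and the continuity of the Tracy–Widom law, the left side tends to $\mathbb P(S\le a)$. ∎

## 8. Proof of Theorem 2

**(a)** Put $D=D_c$ and $d=(n+1)(m+1)$. Since $S\in\mathcal C$, the events $\{S\le c\}$ and $\{S\in D\}$ agree almost surely.

The polyhedron $D$ is bounded above and closed under decreasing coordinates. So it is the sum of a polytope and the negative orthant. Its maximal elements therefore form a bounded set $\mathcal M$, and $\mathcal M\subset\mathcal C$ by the definition of $D$.

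Consider the distribution $\mu=(-1)^d\big(\prod_{i,j}\partial_{a_{ij}}\big)\mathbf 1_D$. If $a\in D$ is not maximal, some coordinate of $a$ can be both increased and decreased within $D$. No defining inequality of $D$ that is tight at $a$ involves this coordinate, so $\mu$ vanishes near $a$. Thus $\mu$ has compact support in $\mathcal M$, and the integral in the theorem is $\mu(F)$.

Let $\xi$ be independent of $S$, with a smooth density compactly supported in the interior of $\mathcal C\cap(0,\infty)^d$. Let $F_\varepsilon$ be the distribution function of $S-\varepsilon\xi$, which is smooth. Integration by parts gives
$$\mathbb P(S-\varepsilon\xi\in D)=\mu(F_\varepsilon).$$
To justify this, condition on $S$. The conditional distribution function vanishes outside a translate of the positive orthant, and that translate meets $D$ in a compact set. Its derivatives are bounded uniformly in $S$, so we may then take expectations.

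For $a$ near $\mathcal M$ we have $a+\varepsilon\xi\in\mathcal C$. So Theorem 1 gives $F_\varepsilon(a)=\mathbb E F(a+\varepsilon\xi)$ there. Since $F$ is smooth, $\mu(F_\varepsilon)\to\mu(F)$ as $\varepsilon\downarrow0$. Since $D$ is closed and decreasing, $\mathbb P(S-\varepsilon\xi\in D)\to\mathbb P(S\in D)$. This proves (a).

**(b)** For $\varepsilon>0$, Theorem 1 gives
$$\begin{aligned}&F(t,\alpha,\beta,\alpha+\beta-t)-F(t-\varepsilon,\alpha,\beta,\alpha+\beta-t)\\&\qquad=\mathbb P\big(t-\varepsilon<S_{00}\le t,\ S_{10}\le\alpha,\ S_{01}\le\beta,\ S_{11}\le\alpha+\beta-t\big).\end{aligned}$$
Because $S_{11}\le S_{10}+S_{01}-S_{00}$, this lies between
$$\mathbb P(t-\varepsilon<S_{00}\le t,\ S_{10}\le\alpha-\varepsilon,\ S_{01}\le\beta)$$
and the same probability with $\alpha$ in place of $\alpha-\varepsilon$. In particular, the integrand in (b) is nonnegative.

Sum over a partition of $(-M,M]$ into intervals of length $\varepsilon$, and let $\varepsilon\to0$. Since $F$ is smooth and $S_{10}$ has no atoms,
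$$\int_{-M}^M\frac{\partial F}{\partial a_{00}}(t,\alpha,\beta,\alpha+\beta-t)\,dt=\mathbb P(-M<S_{00}\le M,\ S_{10}\le\alpha,\ S_{01}\le\beta).$$
Let $M\to\infty$. ∎
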